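\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{convention}{Convention}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\sys}{\mathrm{sys}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\thick}{\mathrm{thick}}

\title{Algebraic intersection for surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

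\begin{document}

\begin{abstract}
We prove that the minimum of the algebraic intersection form over hyperbolic surfaces of genus $g$ lies between $(\frac12-o(1))(\log g)^{-2}$ and $(\frac98+o(1))(\log g)^{-2}$. The lower bound holds for every Riemannian metric of the same area. Along the way we prove the orientable case of the length product conjecture of Balacheff, Karam and Parlier, and we obtain hyperbolic surfaces with systole at least $(\frac43-o(1))\log g$ in every genus.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $M$ be a closed, connected, oriented Riemannian surface. Its \emph{algebraic intersection form} is the number
\begin{equation*}
K(M)=\sup_{\alpha,\beta}\frac{|\Int(\alpha,\beta)|}{\ell_M(\alpha)\ell_M(\beta)}.
\end{equation*}
The supremum is over pairs of oriented simple closed geodesics, $\Int$ is the algebraic intersection number, and $\ell_M$ is length. We write $\Vol(M)$ for the area, and $\sys(M)$ (resp.\ $\sys_h(M)$) for the least length of a homotopically (resp.\ homologically) nontrivial closed curve.

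Jiang and Pan \cite{JP24} proved that $K$ has a minimum on the moduli space $\M_g$ of hyperbolic surfaces of genus $g\geq2$, and that this minimum lies between $C_1(\log g)^{-2}$ and $C_2(\log g)^{-2}$ for universal constants $C_1,C_2>0$. The value of $C_1$ given by their proof is below $2^{-34}$. They raised the following problem.

\begin{question}[\cite{JP24}]\label{q:limit}
Is the sequence $(\log g)^2\min_{X\in\M_g}K(X)$ convergent?
\end{question}

We do not decide convergence, but we determine this sequence asymptotically up to a factor $9/4$.

\begin{theorem}\label{thm:main}
As $g\to\infty$ through all integers,
\begin{equation*}
\frac{\frac12-o(1)}{(\log g)^2}\leq\min_{X\in\M_g}K(X)\leq\frac{\frac98+o(1)}{(\log g)^2}.
\end{equation*}
\end{theorem}

The lower bound needs no assumption on the curvature or on the systole.

\begin{theorem}\label{thm:riem}
For every $\epsilon>0$ there is $g_0$ such that every closed oriented Riemannian surface $M$ of genus $g\geq g_0$ satisfies
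\begin{equation*}
K(M)\Vol(M)\geq(2\pi-\epsilon)\frac{g}{(\log g)^2}.
\end{equation*}
\end{theorem}

\begin{remark}
We also show that $K(M)\leq2/\sys_h(M)^2$ (Proposition \ref{prop:upper}). Theorem \ref{thm:riem} therefore implies
\[
\sys(M)^2\leq\sys_h(M)^2\leq(1+o(1))\frac{(\log g)^2}{\pi g}\Vol(M).
\]
For $\sys(M)$ this is the asymptotic systolic inequality of Katz and Sabourau \cite{KS05}. So any increase of the constant $2\pi$ would improve their constant.
\end{remark}

Two ingredients are of independent interest. The first enters the lower bound. It proves \cite[Conjecture 1.6]{BKP21} for orientable surfaces, with $\Z$ in place of the conjectured coefficients $\Z_2=\Z/2\Z$.

\begin{theorem}\label{thm:product}
There is a universal constant $C$ such that every closed oriented Riemannian surface $M$ of genus $g\geq2$ has closed geodesics $\alpha_1,\dots,\alpha_{2g}$ which form a basis of $H_1(M;\Z)$ and satisfy
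\begin{equation*}
\prod_{i=1}^{2g}\ell_M(\alpha_i)\leq(C\log g)^{2g}\left(\frac{\Vol(M)}{g}\right)^{g}.
\end{equation*}
\end{theorem}

The second enters the upper bound.

\begin{theorem}\label{thm:systole}
There is a universal constant $C$ such that, for every $g\geq2$,
\begin{equation*}
\max_{X\in\M_g}\sys(X)\geq\frac43\log g-\frac43\log\log g-C.
\end{equation*}
\end{theorem}

\subsection{Background and motivation}
Massart and Muetzel \cite{MM14} showed that every Riemannian surface of positive genus satisfies $1/\Vol(M)\leq K(M)\leq9/\sys_h(M)^2$. A lower bound for $K\cdot\Vol$ of order $g/(\log g)^2$ follows from the short homology bases of Balacheff, Parlier and Sabourau \cite{BPS12} when $\sys_h^2$ is at least a constant times $\Vol/g$; see \cite{Bou23,JP24}. For hyperbolic metrics this hypothesis was removed in \cite{JP24}. The same order for hyperbolic metrics also follows from an earlier theorem of Balacheff, Karam and Parlier \cite[Theorem 1.10]{BKP21}. For general metrics, those authors proved Theorem \ref{thm:product} with the bound $(C\,\Vol(M))^g$, and noted that their conjecture would give a short pair of intersecting curves. We know of no earlier lower bound for $K\cdot\Vol$ that holds for all metrics and grows with the genus.

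Upper bounds for $\min K$ come from surfaces with large systole. Buser and Sarnak \cite{BS94} obtained $\sys\geq\frac43\log g-C$ along a sparse sequence of genera. For all large genera, the coefficient of $\log g$ was shown to be at least $19/120$ by Katz and Sabourau \cite{KS25}, $2/9$ by Liu and Petri \cite{LP23}, and recently $1$ by Cai \cite{Cai26}. Cai's result and Torkaman's bound $4/\sys^2$ for the geometric analogue of $K$ \cite{Tor23} give the upper bound of Theorem \ref{thm:main} with $4$ in place of $9/8$.

The constants in Theorem \ref{thm:main} are the values of $2/c^2$ at $c=2$ and $c=4/3$. These are the coefficients of $\log g$ in the classical area bound for the systole and in the Buser--Sarnak examples. The preprint \cite{BM26} announces that $4/3$ is the optimal coefficient for hyperbolic systoles. We make no use of that statement.

\subsection*{Sketch of the proof}
For the lower bounds we compare $M$ with its conformal hyperbolic metric by the length--area method, as Katok did for the entropy \cite{Kat82}. In a thin collar, the cost of crossing is compensated by the shortness of the core curve. A greedy choice of cycles pairs each crossing with a core curve and gives Theorem \ref{thm:product}. It also shows that if $K(M)$ is small, then the hyperbolic metric has large injectivity radius on most of the surface (Lemma \ref{lem:few}).

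The central step is combinatorial (Proposition \ref{prop:two}). If a graph in $M$ has radius $R$ and enough genus per unit length, then it contains two loops of length about $2R$ with algebraic intersection at least \emph{two}. So, if $K(M)$ is too small, star-shaped regions of radius slightly more than $\log g$ have little genus. Such regions obey nearly the same isoperimetric inequality as regions in $\H^2$. This is incompatible with a partition of unity made of exponentials of distance functions, of the kind used by Besson, Courtois and Gallot \cite{BCG95}.

For the upper bound, we observe that the homological systole survives connected sums. We then write every large integer as a sum of genera of covers of congruence surfaces of levels $3^a5^b$.

\tableofcontents

\section{Thick-thin decomposition and circle graphs}\label{sec:graph}

In this section we build a graph in $M$ that carries all the homology and whose edges have controlled lengths.

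\subsection{Notation}
Every nonzero integral homology class has a shortest representative among finite unions of closed curves. After splitting at double points, it consists of simple closed geodesics. Hence
\begin{equation}\label{eq:all}
|\Int(\alpha,\beta)|\leq K(M)\ell_M(\alpha)\ell_M(\beta)
\end{equation}
for all rectifiable closed curves $\alpha,\beta$.

For a subset $E$ of $M$, or a space $E$ with a continuous map to $M$, let $\gen(E)$ be half the rank of $\Int$ on the image of $H_1(E;\R)$. This number is monotone under inclusion. For a compact subsurface it is the sum of the genera of the components.

\begin{convention}\label{conv}
In Sections \ref{sec:graph}, \ref{sec:bases} and \ref{sec:estimate}, the surface $M$ has genus $g\geq2$ and is scaled so that $\Vol(M)=4\pi(g-1)$. Its metric is $\rho^2$ times a hyperbolic metric $X$. Balls $B(p,t)$ and the injectivity radius $\inj$ refer to $X$. Throughout, $C$ denotes a positive universal constant and $C(s)$ a positive constant depending only on $s$. Their values may change from line to line.
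\end{convention}

\subsection{Collars}
We use the collar theorem \cite[Theorems 4.1.1 and 4.1.6]{Bus10}. Disjoint simple closed geodesics of $X$ have disjoint embedded collars. For a geodesic of length $l$, the collar has half-width $\operatorname{arcsinh}(1/\sinh(l/2))$, metric $du^2+l^2\cosh^2u\,d\theta^2$ with $\theta\in\R/\Z$, and boundary circles of length at least $2$. Simple closed geodesics of length at most $2\operatorname{arcsinh}1$ are pairwise disjoint.

A shortest noncontractible loop at $y\in X$ is simple and has length $2\,\inj(y)$. If $\gamma$ is the closed geodesic homotopic to it, the displacement formula for hyperbolic isometries gives
\begin{equation}\label{eq:inj}
\ell_X(\gamma)\cosh d_X(y,\gamma)\leq2\sinh\inj(y).
\end{equation}

Let $\gamma_1,\dots,\gamma_k$ be the simple closed geodesics of $X$ of length at most $1/4$, numbered so that their lengths satisfy $l_1\geq\dots\geq l_k$. Here $0\leq k\leq3g-3$. Let $A_j$ be the part $\{l_j\cosh u\leq1\}$ of the collar of $\gamma_j$, and let $a_j$ be its $M$-area. Let $X_\thick$ be the complement of the interiors of the $A_j$. By \eqref{eq:inj}, $\inj>1/8$ on $X_\thick$.

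\subsection{Circles in the thick part}
Put $r=1/100$, and let $P$ be a maximal subset of $X_\thick$ with mutual $X$-distances at least $r$. Then $|P|\leq Cg$, and the balls $B(p,2r)$ overlap with multiplicity at most $C$. By the Cauchy--Schwarz inequality,
\[
\ell_M(\partial B(p,t))^2\leq2\pi\sinh t\int_{\partial B(p,t)}\rho^2\,d\ell_X .
\]
Averaging over $t$, we find $r_p\in[r,3r/2]$ for which the left side is at most $C$ times the $M$-area of $B(p,2r)$. Let $D_p$ be the closed $X$-disc of radius $r_p$ about $p$, and put $S_p=\partial D_p$ and $w_p=\ell_M(S_p)$. Then
\begin{equation}\label{eq:w}
\sum_{p\in P}w_p^2\leq Cg,\qquad\sum_{p\in P}w_p\leq Cg.
\end{equation}
The interiors of the discs cover $X_\thick$. Since $|r_p-r_q|<d_X(p,q)$ for $p\neq q$,
\begin{equation}\label{eq:meet}
D_p\cap D_q\neq\emptyset\quad\Longrightarrow\quad S_p\cap S_q\neq\emptyset.
\end{equation}
The union $\G_0=\bigcup_{p\in P}S_p$ is a finite embedded graph.

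\begin{lemma}\label{lem:push}
Let $Q\subset P$. Every closed curve in $\bigcup_{p\in Q}D_p$ is homotopic in $M$ to a closed curve in $\bigcup_{p\in Q}S_p$. The same holds, relative to endpoints, for paths with endpoints on $\bigcup_{p\in Q}S_p$.
\end{lemma}

\begin{proof}
Cut the curve at points $z_i$ into pieces whose diameter is less than $r$ and less than the distance between any two disjoint discs. Choose $p_i\in Q$ with $z_i\in D_{p_i}$, and join $z_i$ inside $D_{p_i}$ to a point $z_i'\in S_{p_i}$. At the endpoints of a path, take $z_i'=z_i$. Consecutive discs meet, so by \eqref{eq:meet} we can join $z_i'$ to $z_{i+1}'$ in $S_{p_i}\cup S_{p_{i+1}}$. Each resulting quadrilateral lies in the embedded disc $B(p_i,5r)$, and is therefore contractible.
\end{proof}

\subsection{Arcs across the collars}
The annulus $A_j$ is conformal to a flat cylinder of circumference $1$ and height $\frac2{l_j}\arccos l_j\leq\pi/l_j$. Its part $\{l_j\cosh u\leq1/2\}$ has height $\frac2{l_j}\arccos(2l_j)\geq1/l_j$. This part is at distance at least $\log2$ from $X_\thick$, so it misses all the discs $D_p$.

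By Cauchy--Schwarz and averaging, this part contains a circle $\beta_j=\{u=\mathrm{const}\}$ of $M$-length at most $\sqrt{a_jl_j}$. Likewise, $A_j$ is crossed by an arc $\{\theta=\mathrm{const}\}$ of $M$-length at most $\sqrt{\pi a_j/l_j}$. Follow this arc from $\beta_j$ in both directions until it first hits $\G_0$, and call the resulting subarc $\xi_j$. Thus
\begin{equation}\label{eq:collar}
\ell_M(\beta_j)\leq\sqrt{a_jl_j},\qquad\ell_M(\xi_j)\leq\sqrt{\pi a_j/l_j}.
\end{equation}
Let $\G=\G_0\cup\xi_1\cup\dots\cup\xi_k$, with each $\xi_j$ a single edge. The circle $\beta_j$ meets $\G$ in exactly one point, where it crosses $\xi_j$.

\begin{lemma}\label{lem:onto}
The map $H_1(\G;\Z)\to H_1(M;\Z)$ is surjective.
\end{lemma}

\begin{proof}
Each endpoint of $\xi_j$ lies in a disc with centre in $X_\thick$. Prolong $\xi_j$ inside these discs to a path in $A_j$ joining the two boundary circles. Every closed curve is homotopic to a concatenation of such paths and of paths in $X_\thick$. This is a concatenation of arcs $\xi_j$ and of paths in $\bigcup D_p$, and Lemma \ref{lem:push} applies to the latter.
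\end{proof}

\section{Existence of short homology bases}\label{sec:bases}

Here we prove Theorem \ref{thm:product} and deduce that $X$ has few short curves when $K(M)$ is small. We need the following girth estimate.

\begin{theorem}[\cite{BT97,BS02}; see also \cite{BPS12}]\label{thm:girth}
A finite graph with first Betti number $n\geq1$ and positive edge weights of sum $W$ has a simple cycle of weight at most $CW\log(n+1)/n$.
\end{theorem}

The graph need not be connected, since we may identify one vertex from each component. Theorem \ref{thm:girth} was used in \cite{BKP21} to bound length products on graphs. The selection of edges below follows the idea of the greedy spanner \cite{ADDJS}.

\subsection{A greedy basis}

\begin{proof}[Proof of Theorem \ref{thm:product}]
The inequality is scale invariant, so we adopt Convention \ref{conv}. Let $J$ be the set of $j$ such that the ends of $\xi_j$ lie in the same component of $\G_0\cup\xi_1\cup\dots\cup\xi_{j-1}$. For $j\in J$, some cycle crosses $\beta_j$ once and misses every $\beta_i$ with $i>j$. So the $\beta_j$, $j\in J$, are independent in $H_1(M;\Z_2)$. Let $U$ be their span.

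Go through the edges of $\G$, first those of $\G_0$ and then $\xi_1,\dots,\xi_k$ in this order. Starting from the vertex set, keep an edge in either of two cases:
\begin{itemize}
\item it joins two components of the graph kept so far (a \emph{forest edge});
\item it closes a cycle whose class in $H_1(M;\Z_2)$ is outside the span of $U$ and of the cycles kept so far (a \emph{closing edge}).
\end{itemize}
Discard it otherwise. Discarding changes neither the components nor the span of the cycles modulo $U$. By intersecting with $\beta_j$, we see that $\xi_j$ is a closing edge exactly when $j\in J$. By Lemma \ref{lem:onto}, there are $2g-|J|$ closing edges.

Give each edge $e$ of $\G_0$ the weight $w(e)=\ell_M(e)$, and put $w(\xi_j)=\sqrt{l_j}\,\ell_M(\xi_j)$. By \eqref{eq:w} and \eqref{eq:collar}, the total weight is at most $Cg+\sum_j\sqrt{\pi a_j}\leq Cg$. For a closing edge $e$, let $c_e$ be a simple cycle of least weight among those formed by $e$ and edges kept before $e$. We claim that
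\begin{equation}\label{eq:basis}
\{c_e: e\text{ a closing edge}\}\cup\{\beta_j:j\in J\}
\end{equation}
is a basis of $H_1(M;\Z)$.

Let $\G'$ be the union of the kept graph and the $\beta_j$, $j\in J$. The matrix of the cycles $c_e$ with respect to the closing edges is triangular with diagonal entries $\pm1$. So \eqref{eq:basis} is a basis of $H_1(\G';\Z)$. By construction, $H_1(\G';\Z)\to H_1(M;\Z)$ is an isomorphism modulo $2$, hence injective with finite cokernel. The cokernel embeds in $H_1(M,\G';\Z)\cong H^1(M\setminus\G';\Z)$, which is torsion free. This proves the claim.

Next we bound the lengths. Number the closing edges so that $w(c_{e_1})\geq w(c_{e_2})\geq\cdots$. The forest edges together with $e_1,\dots,e_n$ form a graph of first Betti number $n$. In any simple cycle of this graph, the edge examined last is a closing edge $e_i$ with $i\leq n$. The cycle then has weight at least $w(c_{e_i})\geq w(c_{e_n})$. Theorem \ref{thm:girth} gives $w(c_{e_n})\leq Cg\log g/n$. Thus, for every set $E$ of closing edges,
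\begin{equation}\label{eq:subset}
\prod_{e\in E}w(c_e)\leq\frac{(Cg\log g)^{|E|}}{|E|!}\leq e^{Cg}(\log g)^{|E|}.
\end{equation}
If $e\subset\G_0$, then $\ell_M(c_e)=w(c_e)$. If $e=\xi_j$, then $c_e$ uses only arcs $\xi_i$ with $l_i\geq l_j$, so $\ell_M(c_e)\leq w(c_e)/\sqrt{l_j}$. By \eqref{eq:collar},
\begin{equation}\label{eq:pair}
\ell_M(c_{\xi_j})\,\ell_M(\beta_j)\leq w(c_{\xi_j})\sqrt{a_j}\leq w(c_{\xi_j})\,e^{a_j}.
\end{equation}
Since $\sum a_j\leq4\pi g$, the product of the lengths of the curves \eqref{eq:basis} is at most $e^{Cg}(\log g)^{2g-|J|}\leq(C\log g)^{2g}$. Finally, replace each curve by a shortest closed geodesic in its free homotopy class.
\end{proof}

Each additional short cycle saves a factor $\log g$ in the product.

\begin{proposition}\label{prop:gain}
Let $m\geq0$ and $B\geq1$. Suppose that $\G_0$ contains $m$ cycles of $M$-length at most $B$ which are independent in $H_1(M;\Z_2)$. Then
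\[
K(M)\geq\frac{(\log g)^{m/g}}{CB^2(\log g)^2}.
\]
\end{proposition}

\begin{proof}
We first find a basis $\alpha_1,\dots,\alpha_{2g}$ of $H_1(M;\Z_2)$ with
\begin{equation}\label{eq:gain}
\prod_i\ell_M(\alpha_i)\leq e^{Cg}B^{2g}(\log g)^{2g-m}.
\end{equation}
If $m\leq|J|$, take \eqref{eq:basis}. Otherwise, $m-|J|$ of the given cycles are independent modulo $U$. Modulo $U$, they lie in the span of the $c_e$ with $e\subset\G_0$, so they can be exchanged for $m-|J|$ of these $c_e$. There remain $2g-m$ cycles $c_e$, including all the $c_{\xi_j}$. Now \eqref{eq:subset} and \eqref{eq:pair} give \eqref{eq:gain}.

We conclude with the determinant argument of \cite{BKP21}. The matrix $(\Int(\alpha_i,\alpha_j))$ has odd determinant. So there is a permutation $\sigma$ with $\Int(\alpha_i,\alpha_{\sigma(i)})\neq0$ for all $i$. Multiplying the corresponding inequalities \eqref{eq:all} gives $1\leq K(M)^{2g}\prod_i\ell_M(\alpha_i)^2$.
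\end{proof}

\subsection{Counting short curves}

\begin{lemma}\label{lem:few}
Let $s\geq1$ and $\epsilon>0$. If $g$ is large in terms of $s$ and $\epsilon$, and $K(M)\leq(\log g)^{-2}$, then $k\leq\epsilon g$, and at most $\epsilon g$ points $p\in P$ have $\inj(p)\leq s$.
\end{lemma}

\begin{proof}
Extend $\{\gamma_1,\dots,\gamma_k\}$ to a maximal family $\Gamma$ of disjoint simple closed geodesics of $X$ of length at most $2s$.

Let $p\in P$ have $\inj(p)\leq s$. The geodesic homotopic to a shortest loop at $p$ either belongs to $\Gamma$ or crosses a member of $\Gamma$. In the second case the loop itself meets that member. Using \eqref{eq:inj} in the first case, we find in both cases some $\gamma\in\Gamma$ with $\ell_X(\gamma)\cosh d_X(p,\gamma)\leq2s\cosh s$. The $u$-neighbourhood of $\gamma$ has $X$-area at most $2\ell_X(\gamma)\sinh u$, and the balls $B(p,r/2)$ are disjoint. So there are at most $C(s)|\Gamma|$ such points. It is therefore enough to show that, for each fixed $\eta>0$, we have $|\Gamma|\leq\eta g$ when $g$ is large.

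Suppose $|\Gamma|>\eta g$. Let $X\setminus\bigcup\Gamma$ have $n$ components, of which $n_+$ have positive genus. The span of $\Gamma$ in $H_1(M;\Z_2)$ has dimension $b=|\Gamma|-n+1$. A component of genus zero has at least three boundary curves. Hence $2|\Gamma|\geq3n-2n_+$, which gives $|\Gamma|\leq3b+2n_+$.

Choose $b$ independent curves of $\Gamma$, and replace any $\gamma_j$ among them by a boundary circle of $A_j$. In each component of positive genus, choose also a simple closed curve in $X_\thick$ that does not separate this component. We obtain $b+n_+\geq\eta g/3$ independent curves in $X_\thick$.

Distinct lifts to $\H^2$ of curves of $\Gamma$ are at distance at least $1/C(s)$, by the collar theorem. Thus a disc $D_p$ meets at most $C(s)$ curves of $\Gamma$ and at most $C(s)$ complementary components. It meets at most one boundary circle of the annuli $A_j$. So it meets at most $C(s)$ chosen curves. For a chosen curve $c$, put $W(c)=\sum_{D_p\cap c\neq\emptyset}w_p$. By \eqref{eq:w}, $\sum_cW(c)\leq C(s)g$. Hence at least $\eta g/6$ chosen curves have $W(c)\leq B$, where $B\geq1$ depends only on $s$ and $\eta$.

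By Lemma \ref{lem:push}, such a curve is homotopic into a subgraph of $\G_0$ of total length at most $B$. Its class is thus a sum of classes of simple cycles of $\G_0$ of length at most $B$. Proposition \ref{prop:gain} now applies with $m\geq\eta g/6$, and gives $(\log g)^{\eta/6}\leq CB^2$. This fails for large $g$.
\end{proof}

\section{Loops with algebraic intersection at least two}

This section is devoted to the following statement. The factor $2$ in its numerator is what leads to $1/2$, rather than $1/4$, in Theorem \ref{thm:main}.

\begin{proposition}\label{prop:two}
Let $G$ be a finite connected metric graph of total length at most $\Lambda$, all of whose points are within distance $R$ of a vertex $x$. Let $G\to M$ be a $1$-Lipschitz map with $h=\gen(G)\geq1$. Then
\[
K(M)\geq\frac{2}{(2R+24\Lambda/h)^2}.
\]
\end{proposition}

\begin{proof}
Approximate the map by a piecewise geodesic map in general position, and replace $G$ by the image. This multiplies $R$ and $\Lambda$ by a factor arbitrarily close to $1$, and does not decrease $h$. So we may assume that $G$ is embedded in $M$, with the induced lengths.

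A regular neighbourhood of $G$ has genus $h$. Cap its boundary circles with discs to get a closed oriented surface $\Sigma$. Loops in $G$ have the same intersection numbers in $\Sigma$ as in $M$. Put $L=2R+24\Lambda/h$. By \eqref{eq:all}, it suffices to refute the assumption
\begin{equation}\label{eq:assume}
|\Int(\alpha,\beta)|\leq1\quad\text{for all loops $\alpha,\beta$ in $G$ of length at most $L$.}
\end{equation}
Some two simple cycles of $G$ have nonzero intersection number. If $h\leq12$, then $2\Lambda\leq L$, and running twice around one of them contradicts \eqref{eq:assume}. So let $h>12$, and put $n=\lceil h/3\rceil$ and $\lambda=2\Lambda/n$. Note that $2R+4\lambda\leq L$.

\medskip
\textbf{Step 1. A one-vertex triangulation.}
We use a tree--cotree decomposition \cite{Epp03}. Let $T$ be a spanning tree of shortest paths from $x$. As long as some edge outside $T$ borders two different faces, delete it. In the end there is one face, and there are $2h$ edges outside $T$. Distances from $x$ to the remaining points have not changed. On each edge outside $T$, mark the point from which the two routes to $x$, along the edge and then through $T$, have equal length. This length is at most $R$.

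Collapsing $T$ presents $\Sigma$ as a $4h$-gon $\Pi$ with sides glued in pairs and with a single vertex. In the universal cover of $\Sigma$, the vertices of the lifts of $\Pi$ correspond to the lifts of $T$. We identify them with the lifts of $x$, and we measure all distances in the preimage $\widetilde G$ of $G$. Each lifted side has a marked point within distance $R$ of its two vertices.

The boundary of the face is a walk of length at most $2\Lambda$ through the $4h$ marked points. Hence the sides of $\Pi$ can be divided into exactly $n$ nonempty \emph{blocks} of consecutive sides so that, in each lift of $\Pi$, the marked points of a block are within distance $\lambda$ of each other. Indeed, cut the walk into $n$ equal parts, and subdivide further if some parts contain no marked point.

The $n$ corners between blocks span a central $n$-gon in $\Pi$. The rest of $\Pi$ consists of one polygon for each block with at least two sides. Triangulate all these polygons by diagonals. This gives a triangulation of $\Sigma/T$ with $4h-2$ triangles, of which $n-2$ are central. Call a triangle \emph{ordinary} if neither it nor any of its three neighbours is central. At most $(n-2)+n$ triangles are not ordinary.

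Let $\Delta$ be a lift of an ordinary triangle. It lies in the lifted polygon of a block; let $y$ be a marked point of that block. All vertices of this polygon are within $R+\lambda$ of $y$. A neighbour of $\Delta$ outside this polygon lies across a side of the block, in the lifted polygon of a block that shares this side and its marked point. Its vertices are thus within $R+2\lambda$ of $y$. Consequently,
\begin{equation}\label{eq:close}
\text{the vertices of $\Delta$ and its neighbours have mutual distances $\leq L$.}
\end{equation}

\medskip
\textbf{Step 2. Symplectic areas.}
Label each lift of $x$ by the class in $H_1(\Sigma;\Z)$ of the projection of a path to it from a fixed lift. For a positively oriented triangle $\Delta$ with labels $a,b,c$, put
\[
\omega(\Delta)=\Int(b-a,c-a)=\Int(a,b)+\Int(b,c)+\Int(c,a).
\]
This integer depends only on the projection of $\Delta$. Two sides of a triangle project to simple loops which coincide or meet only at the vertex, so $\omega(\Delta)\leq1$.

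Extend the labelling affinely over the triangles. It descends to a map from $\Sigma/T$ to the torus $H_1(\Sigma;\R)/H_1(\Sigma;\Z)$ that induces the identity on $H_1$. In symplectic coordinates, the constant $2$-form $\Int$ is $\sum_{i=1}^hdx_i\wedge dy_i$, so its pull-back has integral $h$. Each triangle contributes $\omega(\Delta)/2$. Therefore
\begin{equation}\label{eq:total}
\sum_\Delta\omega(\Delta)=2h.
\end{equation}
(This identity is a dual form of Chapuy's trisection lemma \cite{Cha11}.)

Let $\Delta$ be ordinary, with neighbours $\Delta_1,\Delta_2,\Delta_3$ in the universal cover. If the quadrilateral $\Delta\cup\Delta_i$ has labels $a,b,c,d$ in cyclic order, then
\[
\omega(\Delta)+\omega(\Delta_i)=\Int(c-a,d-b).
\]
If the hexagon formed by all four triangles has labels $v_1,\dots,v_6$, then
\[
\omega(\Delta)+\sum_{i=1}^3\omega(\Delta_i)=\Int(v_3-v_1,v_4-v_2)+\Int(v_6-v_4,v_1-v_5),
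\]
since both sides equal the cyclic sum of the $\Int(v_j,v_{j+1})$. By \eqref{eq:close}, each difference of labels here is the class of a loop in $G$ of length at most $L$. So \eqref{eq:assume} gives
\begin{equation}\label{eq:local}
\omega(\Delta)+\omega(\Delta_i)\leq1,\qquad\omega(\Delta)+\sum_{i=1}^3\omega(\Delta_i)\leq2.
\end{equation}

\medskip
\textbf{Step 3. Counting.}
Give each triangle the charge $\omega$. Let each triangle with $\omega=1$ send $1/5$ across each of its three sides. Afterwards every charge is at most $1$. An ordinary triangle ends with at most $2/5$:
\begin{itemize}
\item if $\omega=1$, it sends $3/5$ and, by \eqref{eq:local}, receives nothing;
\item if $\omega=0$, it receives across at most two sides, by \eqref{eq:local};
\item if $\omega\leq-1$, its charge stays negative.
\end{itemize}
By \eqref{eq:total}, we get $2h\leq\frac25(4h-2)+\frac35(2n-2)$, that is, $h\leq3n-5$. This contradicts $3n\leq h+2$.
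\end{proof}

\section{Surfaces with large homological systole}

In this section we bound $K$ in terms of $\sys_h$ and prove Theorem \ref{thm:systole}.

\subsection{Intersection and homological systole}
The next proposition lowers the constant $9$ of \cite{MM14} and, for algebraic intersections, the constant $4$ of \cite{Tor23}. As in those papers, the point is that crossings cannot be close along both curves.

\begin{proposition}\label{prop:upper}
Every closed oriented Riemannian surface $M$ of positive genus satisfies $K(M)\leq2/\sys_h(M)^2$.
\end{proposition}

\begin{proof}
Put $\sigma=\sys_h(M)$. Fix simple closed geodesics $\alpha,\beta$ and $\eta>0$. Consider transverse pairs $(A,B)$ of embedded oriented multicurves, homologous to $\alpha$ and $\beta$ respectively, with $\ell_M(A)<\ell_M(\alpha)+\eta$ and $\ell_M(B)<\ell_M(\beta)+\eta$. Take a pair with the fewest crossings. Discard null-homologous components, so that every component has length at least $\sigma$.

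Suppose that two distinct crossings are joined by arcs $a\subset A$ and $b\subset B$ of total length less than $\sigma$. The closed curve they form is null-homologous. By symmetry, assume $\ell_M(b)\leq\ell_M(a)$. In $A$, replace $a$ by a copy of $b$ pushed slightly off $B$, to the side from which $A$ arrives. This removes at least two crossings with $B$ and creates at most one. Resolve the self-crossings of the new multicurve according to the orientation. Its homology class is that of $A$, and its length exceeds $\ell_M(A)$ by as little as we wish. This contradicts minimality.

Now take components $A'$ of $A$ and $B'$ of $B$, and give the torus $A'\times B'$ the sum of the two arclength distances. We have shown that the crossings define points at mutual distance at least $\sigma$. The open balls of radius $\sigma/2$ about them are disjoint. Each has area $\sigma^2/2$, because both circles have length at least $\sigma$. Summing over all pairs of components gives
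\[
|\Int(\alpha,\beta)|\leq|A\cap B|\leq2\ell_M(A)\ell_M(B)/\sigma^2.
\]
Let $\eta\to0$.
\end{proof}

\subsection{Connected sums}
Earlier constructions that pass from surfaces with large systole to surfaces of other genera can be found in \cite{BS94,AM}. We use the following one.

\begin{lemma}\label{lem:sum}
Let $X_i\in\M_{g_i}$ satisfy $\sys_h(X_i)\geq L$ for $i=1,\dots,\nu$. Then some hyperbolic surface $X$ of genus $g_1+\dots+g_\nu$ has $\sys_h(X)\geq L$.
\end{lemma}

\begin{proof}
By induction we may take $\nu=2$. Remove a small closed disc from $X_i$, and give the rest its complete conformal hyperbolic metric. Its convex core $Y_i$ has genus $g_i$ and one boundary geodesic. By the Schwarz--Pick lemma, the inclusion $Y_i\to X_i$ does not increase lengths. So nonseparating simple closed curves of $Y_i$ have length at least $L$. As the disc shrinks, it is surrounded by annuli of modulus tending to infinity, and hence the length of $\partial Y_i$ tends to $0$.

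The boundary length of a compact hyperbolic surface can be increased by any amount without shortening any interior simple closed geodesic \cite{Par05}. So we may assume that $\partial Y_1$ and $\partial Y_2$ have the same length, as small as we please. Glue along them to obtain $X$. A nonseparating simple closed geodesic of $X$ is either a nonseparating curve of some $Y_i$, or crosses the whole collar of the gluing curve. In both cases its length is at least $L$, once the gluing curve is short enough.
\end{proof}

\subsection{Congruence surfaces}
The construction and the trace estimate in the next lemma are those of Buser and Sarnak \cite{BS94}. We use composite levels in order to control the genus.

\begin{lemma}\label{lem:congruence}
There is an integer $c\geq1$ such that, for all $q=3^a5^b$ with $a,b\geq0$ and all integers $m\geq1$, some closed hyperbolic surface of genus $1+cmq^3$ has systole at least $4\log q$.
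\end{lemma}

\begin{proof}
The rational quaternion algebra with $i^2=2$, $j^2=3$, $ij=-ji$ is a division algebra and splits over $\R$. Hence its elements
\[
x=x_0+x_1i+x_2j+x_3ij,\qquad x_\mu\in\Z,\quad x_0^2-2x_1^2-3x_2^2+6x_3^2=1,
\]
form a cocompact lattice in $\mathrm{SL}_2(\R)$, in which $x$ has trace $2x_0$ \cite[Chapter 5]{Kat92}. For odd $N\geq3$, let $\Gamma(N)$ be the subgroup of elements $x\equiv1\pmod N$.

If $x\in\Gamma(N)$, then $N^2$ divides $(x_0-1)(x_0+1)$, so $x_0\equiv1\pmod{N^2}$. If $x_0=1$, then $x-1$ has norm zero, so $x=1$. Every other element has $|x_0|\geq N^2-1$, and thus translation length at least $2\operatorname{arccosh}(N^2-1)\geq4\log N$. So $X(N)=\H^2/\Gamma(N)$ is a closed surface with systole at least $4\log N$.

Let $p$ be a prime dividing $N$. The map $1+Ny\mapsto(y_1,y_2,y_3)\bmod p$ is a homomorphism $\Gamma(N)\to(\Z/p\Z)^3$. Its kernel is $\Gamma(pN)$, because $N$ divides $y_0$. Hence $[\Gamma(N):\Gamma(pN)]$ divides $p^3$.

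Let $c+1$ be the genus of $X(15)$. It follows that the genus of $X(15q)$ minus one divides $cq^3$. A cyclic cover of $X(15q)$ of suitable degree has the required genus, and passing to a cover does not decrease the systole.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:systole}]
Let $n\geq1$. For $0\leq i\leq n$, choose $q_i=3^i5^{b_i}$ with $3^n\leq q_i<5\cdot3^n$. In particular $q_n=3^n$. Call the integers $1+cmq_i^3$ with $m\geq1$ \emph{admissible}. We claim that, for a universal constant $C_0$, every integer $g\geq C_0n27^n$ is a sum of admissible integers.

Choose $\nu\in\{n+1,\dots,n+c\}$ with $\nu\equiv g\pmod c$, and put $u=(g-\nu)/c$. The number $q_j^3$ is $27^j$ times an integer prime to $3$. So we can choose $m_0,\dots,m_{n-1}\in\{1,\dots,27\}$ successively such that $27^{j+1}$ divides $u-\sum_{i\leq j}m_iq_i^3$ for each $j<n$. Then
\[
u=\sum_{i<n}m_iq_i^3+mq_n^3
\]
for some integer $m$. The sum over $i<n$ is at most $27\cdot125\,n27^n$, so $m\geq c$ if $C_0$ is large. Write $m$ as a sum of $\nu-n$ positive integers. This expresses $g=\nu+cu$ as a sum of $\nu$ admissible integers, proving the claim.

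For large $g$, take the largest $n$ with $C_0n27^n\leq g$. Then $27^n\geq g/(C\log g)$. Lemmas \ref{lem:congruence} and \ref{lem:sum} give $X\in\M_g$ with
\begin{equation}\label{eq:sysh}
\sys_h(X)\geq4\log3^n\geq\frac43\log g-\frac43\log\log g-C.
\end{equation}
Enlarging $C$ takes care of the remaining genera.

Only \eqref{eq:sysh} is needed for Theorem \ref{thm:main}. To pass to $\sys$, we use Parlier's theorem that a surface maximizing $\sys$ on $\M_g$ also maximizes $\sys_h$ \cite[Theorem 1.1]{Par12}. Such a surface has two intersecting systoles, since otherwise all its systoles could be lengthened in Fenchel--Nielsen coordinates. Two systoles of a closed surface meet at most once, so these two are nonseparating. Thus $\max\sys=\max\sys_h$, and the theorem follows.
\end{proof}

\section{Estimate of the minimum}\label{sec:estimate}

We now prove Theorems \ref{thm:riem} and \ref{thm:main}, with the notation of Section \ref{sec:graph}. The area element of $X$ is denoted by $dA$.

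\subsection{An isoperimetric inequality}
We need the following form of the linear isoperimetric inequality of hyperbolic geometry.

\begin{lemma}\label{lem:iso}
Let $s>0$, and let $f\geq0$ be a Lipschitz function on $X$ that vanishes wherever $\inj\leq s/2$. Then
\[
\int f\,dA\leq\Big(1+\frac{2\pi}s\Big)\int|df|_X\,dA+4\pi\int_0^\infty\gen(\{f>t\})\,dt.
\]
\end{lemma}

\begin{proof}
Let $\Omega\subset\{f>0\}$ be a connected compact smooth subsurface, and let $n$ be the number of its boundary circles that are noncontractible in $X$. Each of these has length at least $s$, so $n\leq\ell_X(\partial\Omega)/s$. The image $H$ of $\pi_1(\Omega)$ in $\pi_1(X)$ is generated by $2\,\gen(\Omega)+n$ elements, and $\Omega$ lifts to an embedded subsurface of $\H^2/H$.

Let $N$ be the convex core of $\H^2/H$, or any complete geodesic if $H$ is trivial. By Gauss--Bonnet, the area of $N$ is at most $2\pi(2\,\gen(\Omega)+n)$. Let $u$ be the distance to $N$. The Lipschitz vector field $(\tanh u)\nabla u$ has norm at most $1$, vanishes on $N$, and has divergence $1$ outside $N$. By the divergence theorem, the area of $\Omega\setminus N$ is at most $\ell_X(\partial\Omega)$. Hence
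\[
\int_\Omega dA\leq(1+2\pi/s)\,\ell_X(\partial\Omega)+4\pi\,\gen(\Omega).
\]
By addition, this holds for disconnected $\Omega$ too.

Let $\tilde f<f$ be smooth. Apply the inequality to $\{\tilde f\geq t\}\subset\{f>t\}$ for regular values $t>0$, and integrate using the coarea formula. Then let $\tilde f\to f$ uniformly and in $W^{1,1}$.
\end{proof}

\subsection{Proofs of the main estimates}

\begin{proof}[Proof of Theorem \ref{thm:riem}]
The product $K\cdot\Vol$ is scale invariant, so we adopt Convention \ref{conv}. Fix $0<\tau<1$. It suffices to show that
\begin{equation}\label{eq:small}
K(M)\leq\frac{\tau^4}{2(\log g)^2}
\end{equation}
is impossible when $g$ is large in terms of $\tau$. Assume \eqref{eq:small}. Let $\epsilon>0$ be small in terms of $\tau$, and let $g$ be large in terms of both. Put $s=1/\epsilon$ and $V=4\pi(g-1)$.

\medskip
\textbf{Step 1. Removing a small part of the surface.}
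By \eqref{eq:w}, there is $\kappa=\kappa(\epsilon)\geq1$ such that at most $\epsilon g$ points of $P$ have $w_p>\kappa$. Let
\[
Q=\{p\in P:\ \inj(p)>s,\ w_p\leq\kappa\},\qquad Y=\bigcup_{p\in Q}D_p.
\]
Then $\inj>s/2$ on $Y$. By Lemma \ref{lem:few}, $|P\setminus Q|\leq2\epsilon g$ and $k\leq\epsilon g$.

Let $E$ be the union of the annuli $A_j$ and of the discs $D_p$ with $p\notin Q$. Its $2$-neighbourhood in $X$ has area at most $C\epsilon g$. Put $\psi=\min\{1,(d_X(\cdot,E)-1)_+\}$, with $\psi=1$ if $E$ is empty. The support of $\psi$ lies in the interior of $Y$, and
\begin{equation}\label{eq:psi}
\int\psi\,dA\geq(1-C\epsilon)V,\qquad\int|d\psi|_X\,dA\leq C\epsilon V.
\end{equation}

\medskip
\textbf{Step 2. A partition of unity.}
Let $\delta$ be the path metric induced by $M$ on $Y$, with $\delta=\infty$ between different components. As $Y$ is a finite union of closed discs, each component is a compact geodesic space with its usual topology. For $p\in Q$, fix $x_p\in S_p$ and define on $Y$
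\[
\delta_p=\delta(x_p,\cdot),\qquad Z=\sum_{p\in Q}e^{-\tau\delta_p},\qquad\phi_p=\frac{e^{-\tau\delta_p}}{Z}.
\]
On a given component, we ignore the indices with $\delta_p=\infty$. Almost everywhere in the interior of $Y$ we have $d\phi_p=-\tau\phi_p(d\delta_p-\vartheta)$, where $\vartheta=\sum_q\phi_q\,d\delta_q$. Since $\sum_p\phi_p=1$ and $|d\delta_p|_M\leq1$, Cauchy--Schwarz gives
\begin{equation}\label{eq:gradient}
\sum_p|d\phi_p|_M\leq\tau\Big(\sum_p\phi_p|d\delta_p|_M^2-|\vartheta|_M^2\Big)^{1/2}\leq\tau.
\end{equation}

For $t>0$, put
\[
\Omega_{p,t}=\{\phi_p>t\},\qquad Q_{p,t}=\{q\in Q:S_q\cap\Omega_{p,t}\neq\emptyset\},
\]
and let $t_0=\epsilon/|Q|$. These sets have three properties.
\begin{enumerate}[(i)]
\item \emph{A shortest path in $Y$ from a point of $\Omega_{p,t}$ to $x_p$ stays in $\Omega_{p,t}$.} Indeed, $\log Z$ is $\tau$-Lipschitz, so $\log\phi_p=-\tau\delta_p-\log Z$ does not decrease along such a path.
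\item \emph{If $t\geq t_0$ and $q\in Q_{p,t}$, then $\delta_p(x_q)\leq R_0:=\tau^{-1}\log(|Q|/\epsilon)+\kappa$.} Indeed, at $y\in S_q\cap\Omega_{p,t}$ we have $\delta_q(y)\leq\kappa/2$. So $Z(y)\geq e^{-\tau\kappa/2}$, and $t_0<e^{-\tau(\delta_p(y)-\kappa/2)}$.
\item \emph{We have $\sum_p\int_0^\infty|Q_{p,t}|\,dt\leq e^\kappa|Q|$.} Indeed, the left side equals $\sum_q\sum_p\max_{S_q}\phi_p$. Since $\log\phi_p$ is $2$-Lipschitz on the component of $x_p$, we have $\max_{S_q}\phi_p\leq e^\kappa\phi_p(x_q)$.
\end{enumerate}

\medskip
\textbf{Step 3. The sets $\Omega_{p,t}$ have little genus.}
Put $\mu=\sqrt{\log g}$. We may assume $\mu\geq2\kappa$.

\begin{quote}
\textbf{Claim.} For $t\geq t_0$, we have $\gen(\Omega_{p,t})\leq C(\epsilon,\tau)\,|Q_{p,t}|/\mu$.
\end{quote}

Write $\Omega=\Omega_{p,t}$, and assume $\gen(\Omega)\geq1$. By (i), $\Omega$ is path connected and contains $x_p$. It is not contained in a single disc, so it meets $S_q$ whenever it meets $D_q$. Thus the discs $D_q$ with $q\in Q_{p,t}$ cover $\Omega$. By Lemma \ref{lem:push}, the graph $G_0=\bigcup_{q\in Q_{p,t}}S_q$ satisfies $\gen(G_0)\geq\gen(\Omega)$. We shall add edges to $G_0$ to make its radius close to $R_0$.

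For $q\in Q_{p,t}\setminus\{p\}$, choose $y\in S_q\cap\Omega$ and a shortest path $\sigma$ in $Y$ from $y$ to $x_p$. Consider a maximal open subarc of $\sigma$ that avoids all the circles indexed by $Q$. It lies in a single disc $D_o$ with $o\in Q$. Its endpoints lie on circles indexed by $Q$ that meet $D_o$, and hence meet $S_o$ by \eqref{eq:meet}. Since $\sigma$ is shortest, the subarc has length at most $3\kappa/2$. Now distinguish two cases.
\begin{itemize}
\item If $\ell_M(\sigma)\leq\mu+2\kappa$, attach an edge of length $\mu+3\kappa$ from $x_q$ to $x_p$.
\item Otherwise, $\sigma$ meets a circle $S_{q'}$ with $q'\in Q$ at some distance $l\in[\mu,\mu+2\kappa]$ from $y$. By (i), $q'\in Q_{p,t}$. Moreover,
\[
\delta(x_q,x_{q'})\leq l+\kappa,\qquad\delta_p(x_{q'})\leq\delta_p(x_q)-(l-\kappa).
\]
Attach an edge of length $l+\kappa$ from $x_q$ to $x_{q'}$.
\end{itemize}
The inclusion of $G_0$ extends to a $1$-Lipschitz map from the resulting abstract graph $G$ to $M$, and $\gen(G)\geq\gen(\Omega)$. The total length of $G$ is at most $(\mu+4\kappa)|Q_{p,t}|\leq3\mu|Q_{p,t}|$.

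Start at any $x_q$ and follow the new edges. An edge of the second kind decreases $\delta_p$ by at least $\frac{\mu-\kappa}{\mu+\kappa}$ times its length, and an edge of the first kind ends at $x_p$. So we reach $x_p$. By (ii) and $|Q|\leq Cg$, every point of $G$ is within distance
\[
R=\frac{\mu+\kappa}{\mu-\kappa}R_0+2(\mu+3\kappa)\leq\tau^{-1}\log g+C(\epsilon,\tau)\mu
\]
of $x_p$. Proposition \ref{prop:two} and \eqref{eq:small} give
\[
2R+\frac{72\mu|Q_{p,t}|}{\gen(\Omega)}\geq\sqrt{\frac2{K(M)}}\geq2\tau^{-2}\log g.
\]
For large $g$, the second term on the left is therefore at least $(\tau^{-2}-\tau^{-1})\mu^2$. This proves the claim.

\medskip
\textbf{Step 4. Conclusion.}
Let $f_p=\psi\,(\phi_p-t_0)_+$, extended by zero outside $Y$. These functions are Lipschitz on $X$. Since $|\cdot|_X=\rho|\cdot|_M$ on covectors, \eqref{eq:gradient} and the choice of $t_0$ give
\[
\sum_pf_p\geq(1-\epsilon)\psi,\qquad\sum_p|df_p|_X\leq|d\psi|_X+\tau\rho.
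\]
We have $\int\rho\,dA\leq V$, because $\int\rho^2dA=\int dA=V$. Also $\{f_p>t\}\subset\Omega_{p,t+t_0}$, so the claim and (iii) yield
\[
\sum_p\int_0^\infty\gen(\{f_p>t\})\,dt\leq\frac{C(\epsilon,\tau)V}{\sqrt{\log g}}.
\]
Apply Lemma \ref{lem:iso} to each $f_p$, sum over $p$, and divide by $V$. With \eqref{eq:psi}, we obtain
\[
(1-\epsilon)(1-C\epsilon)\leq(1+2\pi\epsilon)(\tau+C\epsilon)+\frac{C(\epsilon,\tau)}{\sqrt{\log g}}.
\]
As $\tau<1$, this is false for small $\epsilon$ and large $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\underline{\textbf{Upper bound}}. Apply Proposition \ref{prop:upper} to the surface in \eqref{eq:sysh}. For large $g$ this gives
\[
\min_{X\in\M_g}K(X)\leq\frac{9}{8(\log g-\log\log g-C)^2}.
\]

\underline{\textbf{Lower bound}}. Every $X\in\M_g$ has area $4\pi(g-1)$. So Theorem \ref{thm:riem} gives $K(X)\geq(\frac12-o(1))(\log g)^{-2}$, uniformly on $\M_g$.
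\end{proof}

\end{document}
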